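\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[theo]{Fact}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\HH{{\mathbb H}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Hecke curves and the conjectures of Frey--Mazur and Serre]{On weighted sums of Hecke curves in quotients of the bidisc and application to the conjectures of Frey--Mazur and Serre under $abc$}
\author{Claude}
\date{Autonomous unpublished manuscript}

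\begin{abstract}
We prove that the $abc$ conjecture for a number field $K$ implies the Frey--Mazur conjecture over $K$ and a positive answer to Serre's uniformity question over $K$. Unconditionally, for curves without complex multiplication, both statements hold for all primes exceeding a fixed polynomial in the degree of $K$ and the Szpiro ratios of the curves. These results come from an inequality between height and bad reduction for elliptic curves with isomorphic $p$-torsion. We obtain it by intersecting an algebraic point of a quotient of the bidisc with a weighted sum of totally geodesic curves which is cohomologous to the invariant K\"ahler form.
\end{abstract}

\maketitle

\section{Introduction}

This note is concerned with two uniformity questions about the $p$-torsion $E[p]$ of elliptic curves $E$ over a number field $K$. The Frey--Mazur conjecture, which goes back to \cite{Ma2} (see also \cite{Fr,BT}), asserts that the Galois module $E[p]$ determines $E$ up to isogeny once the prime $p$ exceeds a bound depending only on $K$. Serre \cite{Se} asked whether, beyond such a bound, the Galois action on $E[p]$ is onto $\GL(E[p])$ for every $E$ without complex multiplication. We show that both are consequences of the $abc$ conjecture.

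\begin{theo}\label{main}
Let $K$ be a number field for which the $abc$ conjecture holds. There is a number $p_K$ such that, for every prime $p>p_K$:
\begin{enumerate}
\item two elliptic curves over $K$ whose $p$-torsion Galois modules are isomorphic are isogenous over $K$;
\item for every elliptic curve $E$ over $K$ without complex multiplication over $\bar K$, the representation ${\rm Gal}(\bar K/K)\to\GL(E[p])$ is surjective.
\end{enumerate}
\end{theo}

To our knowledge, neither implication was known, even for $K=\Q$. The general unconditional bounds for $p$ grow with the curves: they are polynomial in the heights, by the work of Masser and W\"ustholz \cite{MW} (see Fact~\ref{transc}). Frey \cite{Fr} related his height conjecture, a consequence of $abc$, to the weaker form of (1) in which one of the two curves is fixed. The analogue of (1) over complex function fields is a theorem of Bakker and Tsimerman \cite{BT}, proved by hyperbolic geometry; see \cite{Sa} for semistable curves over other function fields. Over $\Q$, statement (2) is known except for images in the normalizer of a non-split Cartan subgroup \cite{Se,Ma2,BP}. Over general fields, Borel images are treated under the generalized Riemann hypothesis in \cite{LV}, and the recent preprint \cite{SU} studies Serre's question under a form of the Bombieri--Lang conjecture.

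\medskip

Theorem~\ref{main} rests on an unconditional inequality. Let $E$ be an elliptic curve over a number field $K$ of degree $d$. Let $h(E)$ be the absolute logarithmic Weil height of its $j$-invariant, and let $S(E)$ be the set of finite places $v$ such that no quadratic twist of $E$ over $K_v$, including $E$ itself, has good reduction. Put
$$
n(E)=\frac1d\sum_{v\in S(E)}\log Nv,\qquad \sigma(E)=\frac{h(E)}{1+n(E)},
$$
where $Nv$ is the order of the residue field. We call $\sigma(E)$ the {\em Szpiro ratio} of $E$. It is a twist-invariant form of the usual ratio, with the height in place of the discriminant.

\begin{theo}\label{ineq}
There is an absolute constant $c>0$ with the following property. Let $E,E'$ be elliptic curves over a number field $K$ and let $p\geq5$ be a prime. Assume that either
\begin{enumerate}
\item[(a)] $E[p]\simeq E'[p]$ as Galois modules, and $E,E'$ are not isogenous over $\bar K$; or
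\item[(b)] $E'=E$ has no complex multiplication, and the Galois image in $\GL(E[p])$ lies in a Borel subgroup or in the normalizer of a Cartan subgroup.
\end{enumerate}
Then
$$
n(E)\leq c\,\Bigl(\frac{h(E)+h(E')}{p^{1/4}}+\log p\Bigr).
$$
\end{theo}

\begin{rema}
The starting point is an idea of Koziarz and Maubon \cite{KoM}, also found by M\"oller and Toledo \cite{MT}. On a quotient of the bidisc, totally geodesic curves equidistribute, so their normalized classes tend to the K\"ahler class, and this controls their intersection numbers. We apply it to the surface which parametrizes pairs of elliptic curves with an isomorphism of their $p$-torsion, and we replace the intersection number by the product formula at an algebraic point. The surface varies with $p$, so a limit theorem does not suffice. We choose instead Gaussian weights on the Hecke curves for which the equality of classes is exact, by the Poisson formula. The resulting divisor has bounded degree, but it is very singular at the points to which curves with bad reduction specialize.

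The form and the Green function of Fact~\ref{poisson} are those of Kudla--Millson \cite{KuM} and Kudla \cite{Ku}. Combining the Poisson formula with positivity is in the spirit of \cite{CE}, and the functions of Proposition~\ref{functions} are of the kind constructed by Borcherds \cite{Bo}. The special points that occur are the singular bicusps and the Heegner and anti-Heegner points of \cite{KS,BT}, together with a variant in case (b). Hecke curves of level one were intersected with algebraic points, for another purpose, by Charles \cite{Ch}.
\end{rema}

\begin{rema}
We do not prove either conjecture unconditionally. The $abc$ conjecture is used only in \ref{proofmain}, to ensure that $\sigma(E)$ is bounded as $E$ ranges over the elliptic curves over $K$, and any bound will do. We have not tried to optimize constants or exponents.
\end{rema}

Together with isogeny estimates, Theorem~\ref{ineq} gives an unconditional bound for $p$ in which the heights no longer appear.

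\begin{coro}\label{ratio}
There are absolute constants $C,\kappa$ with the following property. Let $\sigma\geq1$, let $K$ be a number field of degree $d$, and let $E$ be an elliptic curve over $K$ without complex multiplication such that $\sigma(E)\leq\sigma$. Then, for every prime $p>C(d\sigma)^\kappa$:
\begin{enumerate}
\item the Galois image in $\GL(E[p])$ contains $\SL(E[p])$;
\item every elliptic curve $E'$ over $K$ with $\sigma(E')\leq\sigma$ and $E'[p]\simeq E[p]$ is isogenous to $E$ over $K$.
\end{enumerate}
\end{coro}

Bounds in terms of the Szpiro ratio were obtained for torsion points and small points by Hindry and Silverman \cite{HS}; see \cite{GG} for abelian varieties. As an example, a curve over $\Q$ with squarefree minimal discriminant $\Delta_E$ and $|j|\leq|\Delta_E|$ has $\sigma(E)\leq2$. Among these curves the Frey--Mazur conjecture therefore holds unconditionally.

\section{Preliminary results}

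We fix a prime $p\geq5$ and $\epsilon\in\F_p^\times$. Unless otherwise stated, the constants implied by $O(\cdot)$, $\ll$ and $\gg$ are absolute. We put $dd^c=\frac i\pi\partial\bar\partial$, so that $dd^c\log|f|=\dv f$, and we identify divisors with their currents of integration.

Let $Z$ be the coarse moduli space over $\Q$ of triples $(E,E',\psi)$, where $\psi:E[p]\to E'[p]$ is an isomorphism raising the Weil pairing to the power $\epsilon$ (see \cite{KS}). It is a normal, geometrically irreducible affine surface, finite over the plane with coordinates $j=j(E)$ and $j'=j(E')$. For any absolute value we write
$$
\ell=\log^+|j|+\log^+|j'|.
$$

For $\tau$ in the upper half-plane $\HH$, give $E_\tau=\C/(\Z+\Z\tau)$ the homology basis $(1,\tau)$ and the $p$-torsion basis $(1/p,\tau/p)$. Let $\Psi\subset\GL_2(\F_p)$ be the set of the $p^3-p$ matrices of determinant $\epsilon$. Each $\psi\in\Psi$ gives a map
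$$
\pi_\psi:\HH^2\to Z(\C),\qquad(\tau,\tau')\mapsto(E_\tau,E_{\tau'},\psi),
$$
which is unramified outside a discrete set. It identifies $Z(\C)$ with $Y^2/\cG$, where $Y=\Gamma(p)\backslash\HH$ and $\cG\subset\SL_2(\F_p)^2$ projects isomorphically onto each factor. The action of $\SL_2(\Z)$ on $\tau'$ permutes the maps $\pi_\psi$ transitively. A subscript $\psi$ denotes pullback by $\pi_\psi$. We write $y,y'$ for the imaginary parts of $\tau,\tau'$, and $\omega=-\frac12dd^c\log(yy')$ for the invariant K\"ahler form.

Let $M=M_2(\Z)$. For $t\in M_2(\R)$ put
$$
s_t=(t_{11}+t_{21}\tau')\tau-(t_{12}+t_{22}\tau').
$$
For $t\neq0$, the divisor of $s_t$ is empty if $\det t\leq0$, and is the graph of an automorphism of $\HH$ otherwise. A nonzero $t\in M$ is the matrix of an isogeny $E_\tau\to E_{\tau'}$, of degree $\det t$, exactly when $s_t(\tau,\tau')=0$.

We say that $t\in M\setminus pM$, or the corresponding isogeny, is {\em parallel} to $\psi$ if $t\bmod p\in\F_p\psi$, and {\em orthogonal} to $\psi$ if $\tr(\psi^{-1}t)=0$ in $\F_p$. For $m\geq1$, let $H_m^\parallel$ be the divisor on $Z_\C$ whose pullback by $\pi_\psi$ is $\sum\dv s_t$, the sum being over the $t$ of determinant $m$ parallel to $\psi$. Define $H_m^\perp$ in the same way with the orthogonal $t$. Their multiplicities count isogenies satisfying algebraic conditions, so these divisors are invariant under ${\rm Aut}(\C)$. Our weighted sum is
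$$
D=\sum_{m\geq1}\Bigl(e^{-2\pi m/p^{3/2}}H_m^\parallel+e^{-2\pi m/p^{1/2}}H_m^\perp\Bigr).
$$

We give $M_2(\R)$ the bilinear form $\langle t,t'\rangle=\tr(t\,{\rm adj}(t'))$, for which $M$ is self-dual, the Lebesgue measure for which $M$ has covolume $1$, and the norm $|t|^2=\sum t_{ik}^2$. For $t\neq0$ define functions on $\HH^2$ by
$$
R_t=\frac{|s_t|^2}{yy'},\qquad
\xi_t=\frac12e^{-2\pi\det t}\int_{\pi R_t}^\infty e^{-a}\,\frac{da}a\ \geq0.
$$

\begin{fact}\label{poisson}
(i) For every compact $\Omega\subset\HH^2$ there is a constant $A$ such that
$$
\int_\Omega\xi_t\leq A\,e^{-|t|^2/A}\bigl(1+\log^+|t|^{-1}\bigr).
$$
(ii) Let $\Lambda\subset M_2(\R)$ be a lattice of covolume $1$, with dual $\Lambda^\vee$. Write $\sum'$ for the sum over $\Lambda\setminus0$ plus the sum over $\Lambda^\vee\setminus0$. Then
$$
dd^c\,{\sum}'\xi_t=2\omega-{\sum}'e^{-2\pi\det t}\dv s_t.
$$
\end{fact}

\begin{proof}
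The group $\SL_2(\R)^2$ acts on $\HH^2$ and on $M_2(\R)$ by changes of bases, preserving $R_t$ and $\det t$. The quadratic form $\|t\|^2=R_t+2\det t$ equals $|t|^2$ at $(i,i)$, so it is positive definite at every point. We have
$$
\xi_t\leq e^{-\pi\|t\|^2}\log\bigl(1+(\pi R_t)^{-1}\bigr),
$$
and $\int_\Omega\bigl|\log|s_t|\bigr|$ is bounded on the sphere $|t|=1$. This gives (i), and the sum in (ii) converges in $L^1_{\rm loc}$.

Since $\frac12dd^c\log R_t=\dv s_t+\omega$, we find $dd^c\xi_t=\varphi(t)-e^{-2\pi\det t}\dv s_t$, where
$$
\varphi(t)=e^{-\pi\|t\|^2}\Bigl(\frac i2R_t\,\partial\log R_t\wedge\bar\partial\log R_t-\omega\Bigr)
$$
is a smooth form. At $(i,i)$ we have $s_t\,\partial\log R_t=\frac12(z\,d\tau-\bar z\,d\tau')$, with $z=t_{11}+t_{22}+i(t_{21}-t_{12})$. At this point $\varphi(t)$ is therefore $\frac i{8\pi}e^{-\pi|t|^2}$ times
$$
(\pi|z|^2-1)(d\tau\wedge d\bar\tau+d\tau'\wedge d\bar\tau')-\pi z^2\,d\tau\wedge d\bar\tau'-\pi\bar z^2\,d\tau'\wedge d\bar\tau.
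$$
The real and imaginary parts of $z/\sqrt2$ are orthonormal linear forms in $t$. So the coefficients of $\varphi$ are Hermite functions of degree $2$, and the Euclidean Fourier transform multiplies them by $-1$. The form $\langle\,,\rangle$ differs from the Euclidean one by an isometry which fixes $z$. Hence $\hat\varphi=-\varphi$ for $\langle\,,\rangle$, at $(i,i)$ and by equivariance at every point. The Poisson formula gives $\sum_\Lambda\varphi+\sum_{\Lambda^\vee}\varphi=0$. As $\varphi(0)=-\omega$, this reads $\sum'\varphi(t)=2\omega$.
\end{proof}

From now on $\Omega$ is the product of two closed discs of center $i$ and radius $1/2$. Let $\Phi_m\in\Z[j,j']$ be the modular polynomial of all isogenies of degree $m$. It has degree $\delta_m=\sum_{k|m}k$ in each variable, and on $\HH^2$ we have $2\dv\Phi_m=\sum_{t\in M,\,\det t=m}\dv s_t$. It is a product of the classical irreducible modular polynomials, which we take monic in $j$. By Cohen's theorem \cite{Co}, the logarithm of the largest coefficient of such a factor $\Phi$ of $\Phi_m$ is $O(\deg\Phi\cdot\log2m)$. In particular
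\begin{equation}\label{cohen}
\log|\Phi|\leq O(\deg\Phi\cdot\log2m)\quad\text{on }\Omega.
\end{equation}

\begin{fact}\label{average}
(i) A given $t\in M\setminus pM$ is parallel to at most $3p^{-3}|\Psi|$ elements of $\Psi$, and orthogonal to at most $3p^{-1}|\Psi|$ of them.

(ii) Let $P$ be a product of irreducible modular polynomials with $\dv P\leq A\sum_{\psi\in\Psi}D_\psi$ on $\HH^2$. Then $\log|P|\leq O(A|\Psi|\log p)$ on $\Omega$.
\end{fact}

\begin{proof}
The equation $\det\psi=\epsilon$ has at most $2$ solutions on a line through the origin of $M_2(\F_p)$, and at most $2p^2$ on a hyperplane through the origin. This gives (i). It follows that $\dv P\leq6A|\Psi|\sum_mw_m\dv\Phi_m$, where
$$
w_m=p^{-3}e^{-2\pi m/p^{3/2}}+p^{-1}e^{-2\pi m/p^{1/2}}.
$$
Now use \eqref{cohen} and the estimate $\sum_m\delta_m\log(2m)\,e^{-2\pi m/a}\ll a^2\log2a$, valid for $a\geq1$.
\end{proof}

The next two facts control denominators, in particular at $p$. Put $\zeta=e^{2\pi i/p}$, $Q=e^{2\pi i\tau/p}$ and $q=Q^p$, and define $Q',q'$ in the same way from $\tau'$.

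\begin{fact}\label{units}
Let $g$ be a modular unit on $Y$ with algebraic Fourier coefficients. Suppose that $g\circ\gamma$ has order at least $-r$ in $q$ for every $\gamma\in\SL_2(\F_p)$, and let $\lambda_\gamma$ be its leading coefficient. Then $|\lambda_\gamma/\lambda_{\gamma'}|\leq|p|^{-18r}$ for all $\gamma,\gamma'$ and every non-archimedean absolute value on $\bar\Q$.
\end{fact}

\begin{proof}
We use the Siegel functions $g_a$, $a\in\F_p^2\setminus0$, taken up to roots of unity; see \cite[Chapter 2]{KL} for the following properties. They satisfy $g_a\circ\gamma=g_{a\gamma}$, and they span the $\Q$-vector space of modular units modulo constants. For $0\leq a_1<p$, the order of $g_a$ in $q$ is $\frac12B_2(a_1/p)$, where $B_2(x)=x^2-x+\frac16$. Its leading coefficient is $1$ if $a_1\neq0$, and $1-\zeta^{a_2}$ if $a_1=0$.

Write $g={\rm const}\cdot\prod g_a^{e_a}$ with $e_a\in\Q$. The product of all the $g_a$ is constant, so we may assume $\sum e_a=0$. For a line $L\subset\F_p^2$ put $e_L=\sum_{a\in L\setminus0}e_a$, and let $L(\gamma)=\{a:(a\gamma)_1=0\}$. Then $|\lambda_\gamma|$ is a constant multiple of $|p|^{e_{L(\gamma)}/(p-1)}$.

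The mean of $\frac12B_2(k/p)$ over $0<k<p$ is $-1/(12p)$. So the mean order of $g\circ\gamma$, over the $\gamma$ with $L(\gamma)=L$, is $e_L(p+1)/(12p)$. Hence $e_L\geq-12r$ for each $L$. The $p+1$ numbers $e_L$ add up to $0$, so any two of them differ by at most $12r(p+1)\leq18r(p-1)$.
\end{proof}

Let $f\in\Q[Z]$. Evaluating $f$ on pairs of Tate curves shows that each $f_\psi$ has a Laurent expansion in $Q,Q'$, with coefficients in $\Q(\zeta)$ and bounded denominators. Given an integer $r\geq1$, we say that $f$ is {\em $r$-normalized} if each $(qq')^rf_\psi$ is a power series in $Q,Q'$, and $\prod_{\psi\in\Psi}f_\psi$ is a product $P(j,j')$ of irreducible modular polynomials.

\begin{fact}\label{integral}
Let $f$ be $r$-normalized. Then $f$ is integral over $\Z[1/p][j,j']$. For every non-archimedean absolute value on $\bar\Q$, the coefficients of the $f_\psi$ are bounded by $|p|^{-18r}$, and
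$$
\frac1r\log|f(x)|\leq\ell(x)+18\log|p|^{-1}\qquad\text{for all }x\in Z(\bar\Q).
$$
\end{fact}

\begin{proof}
Let $g_\psi(\tau')$ be the coefficient of the lowest power of $Q$ in $f_\psi$, and let $\lambda_\psi$ be the leading coefficient of $g_\psi$. The $g_\psi$ are regular functions on $Y$, of order at least $-r$ in $q'$, and they are the translates of any one of them under $\SL_2(\F_p)$. Since $P$ is monic in $j$, we have $\prod g_\psi=1$. Thus the $g_\psi$ are units and $\prod\lambda_\psi=1$. Fact~\ref{units} gives $|\lambda_\psi|\leq|p|^{-18r}$.

Let $\|f_\psi\|$ be the largest absolute value of a coefficient of $f_\psi$. By Gauss's lemma, $\prod\|f_\psi\|=\|P\|=1=\prod|\lambda_\psi|$. As $\|f_\psi\|\geq|\lambda_\psi|$ for each $\psi$, equality holds for each $\psi$. This proves the bound on the coefficients.

The $k$-th elementary symmetric function of the $f_\psi$ is a polynomial in $\Q[j,j']$ of degree at most $kr$ in each variable. Its Fourier coefficients are bounded by $|p|^{-18kr}$. Since $j\in q^{-1}+\Z[[q]]$, so are its coefficients as a polynomial. The other two assertions follow.
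\end{proof}

Finally, we record the known bounds in terms of heights.

\begin{fact}\label{transc}
There are absolute constants $C_0,\kappa_0$ such that, for elliptic curves $E,E'$ over a number field $K$ of degree $d$:

(i) if $E$ has no complex multiplication and the Galois image does not contain $\SL(E[p])$, then $p\leq C_0\bigl(d(1+h(E))\bigr)^{\kappa_0}$;

(ii) if $E[p]\simeq E'[p]$ and $E,E'$ are not isogenous over $K$, then $p\leq C_0\bigl(d(1+h(E)+h(E'))\bigr)^{\kappa_0}$.
\end{fact}

\begin{proof}
The first assertion is the main theorem of \cite{MW}. For the second, let $A=E\times E'$ and let $B$ be the quotient of $A$ by the graph of the isomorphism. By \cite[Th\'eor\`eme 1.4]{GR}, there is a $K$-isogeny $B\to A$ whose degree is bounded by a fixed polynomial in $d$ and the stable Faltings height of $A$. That height is at most $\frac1{12}(h(E)+h(E'))+O(1)$. If the degree were less than $p$, the kernel of $A\to B\to A$ on $A[p]$ would be exactly the graph. But ${\rm End}_KA={\rm End}_KE\times{\rm End}_KE'$, so this kernel is a product of subgroups of $E[p]$ and $E'[p]$, a contradiction.
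\end{proof}

\section{Proofs}

\subsection{The main ingredient}\hfill

\medskip

We approximate $D$ by divisors of regular functions, keeping control of their size at the archimedean place.

\begin{prop}\label{functions}
There is a sequence of $r_N$-normalized functions $f_N\in\Q[Z]$ such that:
\begin{enumerate}
\item $\dv f_N$ is a finite combination of the $H_m^\parallel$ and $H_m^\perp$ with non-negative integer coefficients, and for $m\leq p^2$ each coefficient is at least $r_N/2$ times the corresponding coefficient of $D$;
\item for every $x\in Z(\C)$,
$$
\limsup_{N\to\infty}\frac1{r_N}\log|f_N(x)|\leq\ell(x)+O(\log p).
$$
\end{enumerate}
\end{prop}

\begin{proof}
{\em Step 1: a potential for $D$.} For $\psi\in\Psi$ consider the lattices
$$
T=\{t\in M:\tr(\psi^{-1}t)=0\text{ in }\F_p\},\qquad T'=\{t\in M:t\bmod p\in\F_p\psi\}.
$$
The first has index $p$ in $M$, and its dual is $p^{-1}T'$. So $\Lambda=p^{-1/4}T$ has covolume $1$, and $\Lambda^\vee=p^{-3/4}T'$. The function $\sum'\xi_t$ of Fact~\ref{poisson} depends only on the isomorphism class of $(E_\tau,E_{\tau'},\psi)$. It is therefore the pullback $G_\psi$ of a function $G\geq0$ on $Z(\C)$. Separating the terms which come from $pM$, we obtain
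$$
dd^cG_\psi=2\omega-D_\psi-\sum_m\beta_m\dv\Phi_m,\qquad\beta_m=2e^{-2\pi mp^{1/2}}+2e^{-2\pi mp^{3/2}}.
$$

Put $V=\sum\beta_m\log|\Phi_m|$. Since $\Phi_m$ is monic in $j$, the mean of $\log|\Phi_m(j+z,j')|$ over $|z|=1$ is non-negative. Together with Cohen's bound, this shows that $V$ is a plurisubharmonic function on $\C^2$ whose means over these circles are non-negative. Let $\Delta$ be the discriminant modular form, and set
$$
u=-G-\frac16\log\bigl(|\Delta(\tau)\Delta(\tau')|(yy')^6\bigr)-V.
$$
Then $dd^cu_\psi=D_\psi$, so after a change on a null set the $u_\psi$ are plurisubharmonic. We claim that
\begin{equation}\label{bounds}
u\leq\frac\ell6+O(1),\qquad\frac1{|\Psi|}\sum_\psi\int_\Omega u_\psi\geq-O(\log p).
\end{equation}

The function $U=\max_\psi u_\psi$ descends to a plurisubharmonic function of $(j,j')\in\C^2$. We have $G\geq0$ and $-\log(|\Delta|y^6)\leq\log^+|j|+O(1)$, so $U+V\leq\ell/6+O(1)$. Taking means over the circles above gives $U\leq\ell/6+O(1)$, which is the first inequality.

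For the second, \eqref{cohen} gives $V\leq O(1)$ on $\Omega$, so it suffices to bound the mean of $\int_\Omega G_\psi$. By Facts~\ref{poisson}(i) and \ref{average}(i), for an absolute constant $A$ this mean is
$$
\ll\log p\,\sum_{t\in M}\Bigl(p^{-1}e^{-|t|^2/(Ap^{1/2})}+p^{-3}e^{-|t|^2/(Ap^{3/2})}+e^{-|t|^2/A}\Bigr)\ll\log p.
$$
Here the last term in the sum accounts for the vectors of $pM$.

\smallskip

{\em Step 2: the class of $D$.} Fix $\psi$. Let $X$ be the smooth compactification of $Y$, and let $B_1,B_2$ be the polar divisors of $j,j'$ on $X^2$. Enumerate the terms of $D$ as $D=\sum_{i\geq1}a_iH_i$, and let $\bar H_i$ be the closure in $X^2$ of the pullback of $H_i$ to $Y^2$.

By \eqref{bounds}, the function $u-\frac1{12}\log\bigl((1+|j|^2)(1+|j'|^2)\bigr)$ is bounded above, so it extends to a quasi-plurisubharmonic function on $X^2$. Thus $u\in L^1(X^2)$, and $dd^cu+\frac16(B_1+B_2)$ is a closed positive current on $X^2$ which extends the pullback of $D$. By the support theorem it is the sum of $\sum a_i\bar H_i$, which has finite mass, and an effective real divisor supported on the boundary. This divisor is invariant under $\cG$, which acts transitively on the cusps of each factor. Hence
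\begin{equation}\label{class}
dd^cu=\sum_ia_i\bar H_i-b_1B_1-b_2B_2,\qquad b_1,b_2\leq\tfrac16.
\end{equation}
In particular, if $h_i$ is the class of $\bar H_i$ in $H^2(X^2,\R)/\langle B_1,B_2\rangle$, then $\sum a_ih_i=0$.

\smallskip

{\em Step 3: rational approximation.} The $h_i$ are rational, and finitely many of them span the same space as all of them. The tail $\sum_{i>N}a_ih_i$ tends to $0$, so it can be absorbed by small changes in those finitely many coefficients. Moreover, rational solutions of a rational linear system are dense among its real solutions. For $N$ large we thus find positive rational numbers $a_{i,N}$, $i\leq N$, such that
$$
\sum_{i\leq N}a_{i,N}h_i=0,\qquad\max_{i\leq N}|a_{i,N}/a_i-1|\to0.
$$
There are then rational numbers $b_{k,N}\to b_k$ such that
$$
D_N=\sum_{i\leq N}a_{i,N}\bar H_i-b_{1,N}B_1-b_{2,N}B_2
$$
is cohomologous to zero. We keep only large $N$, so that $b_{k,N}\leq1$, that $a_i/2\leq a_{i,N}\leq2a_i$, and that all terms with $m\leq p^2$ occur.

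The divisor $D_N$ is $\cG$-invariant. The group ${\rm Pic}^0(X^2)^\cG$ is finite, because $X/\SL_2(\F_p)$ has genus $0$. So some multiple $r_ND_N$, with all $r_Na_{i,N}\in\Z$, is the divisor of a rational function $f_N$. Replacing it by a power, we may assume that $f_N$ is $\cG$-invariant, that is, $f_N\in\C[Z]$.

The units of $\C[Z]$ are constant: their divisors on $X^2$ are combinations of $B_1$ and $B_2$, whose classes are independent. The divisor of $f_N$ on $Z_\C$ is invariant under ${\rm Aut}(\C)$, hence so is the line $\C f_N$, and we may take $f_N\in\Q[Z]$. Then $\prod_\psi(f_N)_\psi$ is the product of a constant $a\in\Q^\times$ and irreducible modular polynomials. Replace $f_N$ by $f_N^{|\Psi|}/a$ and $r_N$ by $|\Psi|r_N$. Now $f_N$ is $r_N$-normalized and satisfies (1).

\smallskip

{\em Step 4: the size of $f_N$.} Put $u_N=r_N^{-1}\log|f_N|$. By \eqref{class} and dominated convergence, $dd^cu_N=D_N$ tends to $dd^cu$ in mass on the compact surface $X^2$. So there are constants $k_N$ such that $u_N-k_N\to u$ in $L^1(X^2)$. Fact~\ref{average}(ii), with $A=2r_N$, gives
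$$
\frac1{|\Psi|}\sum_\psi\int_\Omega(u_N)_\psi\leq O(\log p).
$$
Comparing with the second inequality of \eqref{bounds}, we get $\limsup k_N\leq O(\log p)$. On $Y^2$ the functions $u_N-k_N$ and $u$ are plurisubharmonic, so $\limsup(u_N-k_N)\leq u$ at every point. The first inequality of \eqref{bounds} now gives (2).
\end{proof}

\subsection{Proof of Theorem~\ref{ineq}}\hfill

\medskip

We first attach a point of $Z$ to the data. In case (a), let $\psi:E[p]\to E'[p]$ be a Galois-equivariant isomorphism. In case (b), the Galois group acts by conjugation on the endomorphisms of $E[p]$ of trace zero, and it stabilizes a line $\F_p\nu$. For a Borel subgroup this is the line of nilpotent elements, and for the normalizer of a Cartan subgroup it lies in the Cartan algebra. Since $\det(1+a\nu)=1+a^2\det\nu$ and $p\geq5$, we can scale $\nu\neq0$ so that $\psi=1+\nu$ is invertible.

For the appropriate $\epsilon$, the triple $x=(E,E',\psi)$ is a point of $Z(L)$ for some finite extension $L$ of $K$. It lies on none of the divisors $H_m^\parallel$, $H_m^\perp$. This is clear in case (a). In case (b) the only isogenies are integers, while $\psi$ is not scalar and $\tr\psi^{-1}=2/\det\psi\neq0$.

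Take $f=f_N$ and $r=r_N$ from Proposition~\ref{functions}, so that $f(x)\in L^\times$. We normalize the absolute values $|\cdot|_w$ of $L$ to extend the usual ones of $\Q$, and write $\ell_w$ for the corresponding value of $\ell(x)$. For $N$ large, Proposition~\ref{functions}(2) and Fact~\ref{integral} give
\begin{equation}\label{all}
\frac1r\log|f(x)|_w\leq\ell_w+
\begin{cases}O(\log p)&\text{if $w$ is archimedean,}\\18\log|p|_w^{-1}&\text{otherwise.}\end{cases}
\end{equation}
We shall prove that there is an absolute constant $c_1>0$ such that
\begin{equation}\label{gain}
\frac1r\log|f(x)|_w\leq2\ell_w-c_1p^{1/4}\log|\varpi|_w^{-1}
\end{equation}
whenever $w$ lies above a place $v\in S(E)$ not dividing $6p$, where $\varpi$ is a uniformizer of $K_v$. The places dividing $6p$ contribute at most $\log6p$ to $n(E)$. The product formula for $f(x)$ will then give
$$
c_1p^{1/4}\bigl(n(E)-\log6p\bigr)\leq2\bigl(h(E)+h(E')\bigr)+O(\log p),
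$$
which is the theorem. To prove \eqref{gain}, embed $\bar K$ in $\bar K_v$ so as to induce $w$, and let $I$ be the inertia group of $K_v$.

\medskip

{\em Potentially multiplicative reduction.} Suppose that $n=-\ord_vj>0$, and put $n'=\max(0,-\ord_vj')$. Then $\ell_w=(n+n')\log|\varpi|_w^{-1}$. If $n+n'\geq p^{1/4}$, then \eqref{gain} follows from \eqref{all}. So assume $n+n'<p^{1/4}$.

Since $p\nmid n$, the image of $I$ in $\GL(E[p])$ has an element of order $p$, and the same is true for $E'$. For a curve with potentially good reduction at $v$, this image has order dividing $12$ \cite{ST}. Hence $n'>0$, and $E,E'$ are quadratic twists of Tate curves whose parameters $q_0,q_0'$ have valuations $n,n'$. Choose $p$-th roots $Q_0,Q_0'$ of these parameters, and use the bases $(\zeta,Q_0)$ and $(\zeta,Q_0')$ of the $p$-torsion. Then $\psi$ becomes a matrix in $\Psi$, and $f(x)=f_\psi(Q_0,Q_0')$.

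There is $\gamma\in I$ which is a square and multiplies $\varpi^{1/p}$ by $\zeta$. It acts on $E[p]$ and $E'[p]$ by $\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&n'\\0&1\end{smallmatrix}\right)$, and $\psi$ intertwines the two actions. In case (b) this holds because an element of order $p$ which stabilizes $\F_p\nu$ fixes $\nu$. Therefore
$$
\psi_{21}=0,\qquad n\psi_{11}=n'\psi_{22}.
$$

Put $k_0=\lfloor p^{3/4}/\sqrt{nn'}\rfloor$, so that $1\leq k_0<p$. For $1\leq k\leq k_0$, these relations give a residue class $e_k$ modulo $p$ such that all the matrices
$$
t=\begin{pmatrix}kn'&b\\0&kn\end{pmatrix},\qquad b\equiv e_k\pmod p,
$$
are parallel to $\psi$. Their determinant is at most $p^{3/2}$. The sum over $b$ of the divisors of $s_t=kn'\tau-kn\tau'-b$ is the divisor on $\HH^2$ of
$$
W_k=Q^{kn'}-\zeta^{e_k}{Q'}^{kn}.
$$
By Proposition~\ref{functions}(1), there is an integer $r'\geq e^{-2\pi}r/2$ such that
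$$
(qq')^rf_\psi=F\cdot\prod_{k\leq k_0}W_k^{r'}
$$
with $F$ a power series in $Q,Q'$. The left side has $w$-integral coefficients by Fact~\ref{integral}, and each $W_k$ is invertible in $\Z[\zeta]((Q))[[Q']]$. So $F$ has $w$-integral coefficients too, and $|F(Q_0,Q_0')|_w\leq1$. Since $|W_k(Q_0,Q_0')|_w\leq|\varpi|_w^{knn'/p}$, we obtain
$$
\frac1r\log|f(x)|_w\leq\ell_w-\frac{r'}r\cdot\frac{nn'}p\cdot\frac{k_0^2}2\,\log|\varpi|_w^{-1}.
$$
As $nn'k_0^2\geq p^{3/2}/4$, this proves \eqref{gain}.

\medskip

{\em Potentially good reduction.} Suppose that $j$ is integral at $v$. By \cite{ST}, the group $I$ acts on $E[p]$ through automorphisms of the reduced curve. It does not act through $\pm1$, since a quadratic twist would then have good reduction. So some $\gamma\in I$ acts by an automorphism $\iota$ of order $3$, $4$ or $6$, and $j\equiv j_0$ modulo $\varpi$ with $j_0\in\{0,1728\}$.

The eigenvalues of $\gamma$ on $E'[p]$ are those of $\iota$, so they differ from $\pm1$. Hence $E'$ also has potentially good reduction, and $\gamma$ acts on $E'[p]$ by an automorphism $\iota'$ of its reduction. The traces of $\iota$ and $\iota'$ are congruent modulo $p\geq5$, hence equal. In particular $j'\equiv j_0$ modulo $\varpi$.

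Let $\cE_s$ be the curve ${\rm y}^2={\rm x}^3+s{\rm x}+1$ if $j_0=0$, and ${\rm y}^2={\rm x}^3+{\rm x}+s$ if $j_0=1728$. Over a finite extension of $K_v$, with ring of integers $\cO$, we have $E\simeq\cE_{s_0}$ and $E'\simeq\cE_{s_0'}$, where
$$
|s_0|_w,\ |s_0'|_w\leq|\varpi|_w^{1/3}.
$$
After enlarging $\cO$, the \'etale group scheme $\cE_s[p]$ over $\cO[[s]]$ is constant. This identifies $E[p]$ and $E'[p]$ with $\cE_0[p]$, and extends $\psi$ to an isomorphism $\cE_s[p]\to\cE_{s'}[p]$ over $\cO[[s,s']]$. The automorphisms $\iota,\iota'$ lift to $\cE_0$, and $\iota'=\iota^{\pm1}$. The endomorphism $\theta=\iota-\iota^{-1}$ of $\cE_0$ has trace $0$ and degree $3$ or $4$.

We claim that either $\psi$ commutes with $\iota$, or $\tr(\psi^{-1}\theta)=0$. In case (a) we have $\psi\iota=\iota'\psi$. If $\iota'=\iota^{-1}$, then $\psi$ anticommutes with $\theta$, and the trace vanishes. In case (b) we have $\iota\nu\iota^{-1}=a\nu$ for some $a\in\F_p^\times$. If $a=1$, then $\psi$ commutes with $\iota$. Otherwise $\tr(\nu\theta)=a\tr(\nu\theta)$ forces $\tr(\nu\theta)=0$, and the claim follows because $\psi^{-1}$ is proportional to $1-\nu$.

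If $\psi$ commutes with $\iota$, then $\psi\in\F_p[\iota]$, since $\iota$ is not scalar modulo $p$. The elements of $\Z[\iota]$ which reduce into $\F_p\psi$ then form a sublattice of index $p$. By Minkowski's theorem it contains an element $\phi\neq0$ of degree at most $2p$, and $\phi$ is not divisible by $p$. For $1\leq k\leq p^{1/4}$, the isogenies $k\phi$ are parallel to $\psi$ and have degree at most $2p^{3/2}$. If instead $\tr(\psi^{-1}\theta)=0$, then for the same $k$ the isogenies $k\theta$ are orthogonal to $\psi$ and have degree at most $4p^{1/2}$.

In both cases each of these isogenies has weight at least $e^{-8\pi}$ in $D$. By Proposition~\ref{functions}(1), the pullback of $f$ to the product of the modular curves of full level $p$ vanishes to order $\mu\gg rp^{1/4}$ at the points above $(\cE_0,\cE_0,\psi)$. These points are algebraic, so the order may indeed be computed on $\HH^2$ after embedding $\bar\Q$ in $\C$.

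The series $f(\cE_s,\cE_{s'},\psi)\in\cO[[s,s']][1/\varpi]$ therefore has no term of total degree less than $\mu$. By Fact~\ref{integral} it is integral over the normal ring $\cO[[s,s']]$, so it belongs to that ring. Evaluating at $(s_0,s_0')$ gives $|f(x)|_w\leq|\varpi|_w^{\mu/3}$. This proves \eqref{gain} and the theorem. \qed

\subsection{Proof of Corollary~\ref{ratio}}\hfill

\medskip

We may assume that $p>60d+1$ and $p^{1/4}\geq4c\sigma$, where $c$ is the constant of Theorem~\ref{ineq}.

Suppose that (1) fails. By Dickson's classification, either the Galois image lies in a Borel subgroup or in the normalizer of a Cartan subgroup, or its projective image is $A_4$, $S_4$ or $A_5$. A local argument of Serre excludes the last possibility for $p>60d+1$; see \cite[Introduction]{Ma1}. So case (b) of Theorem~\ref{ineq} applies, and
$$
h(E)\leq\sigma\bigl(1+n(E)\bigr)\leq\tfrac12h(E)+\sigma(1+c\log p).
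$$
Thus $h(E)\ll\sigma\log p$. Fact~\ref{transc}(i) gives $p\ll(d\sigma\log p)^{\kappa_0}$, hence $p\ll(d\sigma)^{2\kappa_0}$. This proves (1) for suitable $C$ and $\kappa$.

Now let $\psi:E[p]\to E'[p]$ be a Galois isomorphism as in (2), and suppose that $E$ and $E'$ are not isogenous over $K$. If they are isogenous over $\bar K$, then ${\rm Hom}_{\bar K}(E,E')=\Z\phi$, and the Galois group acts on $\phi$ by a non-trivial quadratic character. It acts by the same character on the nonzero endomorphism $\psi^{-1}\phi$ of $E[p]$. This endomorphism then has trace zero and spans a stable line. That contradicts (1), because $\SL_2(\F_p)$ acts irreducibly on the matrices of trace zero.

So case (a) of Theorem~\ref{ineq} applies to $(E,E')$ and to $(E',E)$. With $H=h(E)+h(E')$, we get
$$
H\leq\sigma\bigl(2+n(E)+n(E')\bigr)\leq\tfrac12H+2\sigma(1+c\log p).
$$
Thus $H\ll\sigma\log p$, and Fact~\ref{transc}(ii) again gives $p\ll(d\sigma)^{2\kappa_0}$. \qed

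\subsection{Proof of Theorem~\ref{main}}\label{proofmain}\hfill

\medskip

The $abc$ conjecture for $K$ states that, for every $\delta>0$ and all $z\in K\setminus\{0,1\}$,
$$
(1-\delta)h(z)\leq\frac1d\sum_v\log Nv+O_{K,\delta}(1),
$$
where $h$ is the absolute logarithmic height and $v$ runs over the finite places at which $z$ reduces to $0$, $1$ or $\infty$. Let $E$ be an elliptic curve over $K$ with $j\neq0,1728$, and take $z=j/1728$. If $v\notin S(E)$ does not divide $6$, then a twist of $E$ has good reduction at $v$. The formulas $j=c_4^3/\Delta_E$ and $j-1728=c_6^2/\Delta_E$ then show that $\ord_vz$ is a non-negative multiple of $3$ and that $\ord_v(z-1)$ is even. Hence
$$
(1-\delta)h(E)\leq\tfrac13h(E)+\tfrac12h(E)+n(E)+O_{K,\delta}(1).
$$
With $\delta=1/12$, this shows that $\sigma(E)$ is bounded by a constant depending only on $K$. The same is trivially true for $j=0$ and $j=1728$.

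Assertion (2) now follows from Corollary~\ref{ratio}(1), since the determinant of the representation is the cyclotomic character, which is surjective when $p$ is unramified in $K$. Assertion (1) follows from Corollary~\ref{ratio}(2) when at least one of the two curves has no complex multiplication. If both have complex multiplication, their $j$-invariants belong to a finite set depending only on $d$, and Fact~\ref{transc}(ii) gives the conclusion. \qed

\end{document}
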